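\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Eb}{\mathcal{E}_{\mathrm{bad}}}
\newcommand{\eps}{\varepsilon}

\title{Superconcentration and noise sensitivity for random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a random $d$-regular graph on $n$ vertices, with $d\ge3$ fixed. We prove that every graph parameter which is Lipschitz under edge switchings has variance $O(n/\log n)$, with exponential tails on the corresponding scale. This improves the martingale bound $O(n)$ for the maximum cut, the minimum bisection and, at small degrees, the independence number. The largest variance of such a parameter is shown to be $n/(\log n)^{1+o(1)}$. We also prove disorder chaos at every degree: rewiring a fraction $t$ of the edges, with $t\log n\to\infty$, decorrelates uniformly chosen optimal configurations, and Gibbs samples at any temperature. The variance bound extends to the $\pm1$ spin glass on a random regular graph. The proofs subtract a random correction term and show that this term only sees short cycles.
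\end{abstract}

\section{Introduction}

A function of many random inputs is {\em superconcentrated} when its variance is of smaller order than the bound given by the Poincar\'e inequality. The classical example is the bound $O(n/\log n)$ of Benjamini, Kalai and Schramm \cite{BKS03} in first-passage percolation. Chatterjee showed that the phenomenon is tied to {\em chaos}, the loss of memory of an optimizer when a small part of the input is resampled. The monograph \cite{Cha14} gives an account of this theory.

Bordenave, Lugosi and Zhivotovskiy \cite{BLZ20} used this link to find the noise sensitivity threshold of the top eigenvector of a Wigner matrix. For sufficiently sparse matrices, the variance of the top eigenvalue $\lambda_1$ is dominated by a slowly relaxing component. Bordenave and Lee \cite{BL22} overcame this by applying the variance formula to $\lambda_1-\cX$, where $\cX$ is an explicit {\em random correction term} that carries the slow component.

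We bring this idea to optimization problems and spin systems on random regular graphs of fixed degree. The martingale method gives variance $O(n)$ for the independence number, the maximum cut, the minimum bisection and the usual free energies \cite{Wor99}. This order is natural on sparse Erd\H{o}s--R\'enyi graphs, whose local structure fluctuates. Regular graphs are locally homogeneous, and smaller fluctuations are expected; see Parisi and Rizzo \cite{PR10} for the prediction in the case of spin glasses. Rigorous confirmations have relied on a fine analysis of the model. When the second moment method applies, small subgraph conditioning gives bounded fluctuations for the free energy \cite{Jan95}. Ding, Sly and Sun \cite{DSS16} proved bounded fluctuations for the independence number when $d$ is large. To our knowledge, no bound $o(n)$ was known for the variance of the maximum cut or the minimum bisection at any fixed $d\ge 3$, or for the independence number of cubic graphs.

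The situation for chaos is similar. Chen and Panchenko \cite{CP18} proved it for near-maximizers of some diluted models of Erd\H{o}s--R\'enyi type with large connectivity, by comparison with fully connected models. At bounded degree, the results of Chatterjee \cite{Cha23} and of Chen, Kim and Sen \cite{CKS24} use couplings with symmetric random signs, which cuts and independent sets do not have.

In this paper we prove superconcentration and chaos on random regular graphs for every $d\ge3$, without any information on the phase of the model.

\subsection{Definition and main results}

Fix $d\ge3$, let $dn$ be even and set $m=dn/2$. Throughout, $n$ is large enough in terms of $d$, and $C,c>0$ depend only on $d$ unless stated otherwise.

\begin{defi}[Random regular graph]
Let $H=[n]\times[d]$. We call $(v,i)\in H$ a half-edge at the vertex $v$. Let $\Omega$ be the set of perfect matchings of $H$, with the uniform measure $\PP$. The pairs of $\omega\in\Omega$ are the edges of a $d$-regular multigraph on $[n]$. We denote by $\cS$ the event that this multigraph is simple.
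\end{defi}

It is classical that $\PP(\cS)\to e^{-(d^2-1)/4}$ and that, given $\cS$, the graph is uniform among simple $d$-regular graphs \cite{Wor99}.

Permutations of $H$ act on $\Omega$. A transposition $\tau=(x\,y)$ exchanges the partners of $x$ and $y$, and is called a {\em switching}. We write $\nabla_\tau f(\omega)=f(\tau\omega)-f(\omega)$. Let $\Gamma$ be the group of permutations of $H$ which preserve the partition of $H$ into vertices. Its elements also permute $[n]$.

\begin{defi}[Lipschitz parameter]
A function $f:\Omega\to\mathbb R$ is invariant if $f(\gamma\omega)=f(\omega)$ for all $\gamma\in\Gamma$, that is, if it depends only on the isomorphism class of the multigraph. It is a Lipschitz parameter if moreover $|\nabla_\tau f|\le1$ for every switching $\tau$.
\end{defi}

Up to a constant factor, examples include the independence number, the maximum cut, the minimum bisection, the domination number, and the logarithm of the partition function of the Ising, Potts and hard-core models. Parameters defined only on simple $d$-regular graphs are also covered. Indeed, let $D$ be the $\ell^1$ distance between edge multiplicities. If $f$ is invariant and $1$-Lipschitz for $D$ on simple graphs, then $\omega\mapsto\min_{G\text{ simple}}\{f(G)+D(\omega,G)\}$ is an invariant extension, and a switching changes it by at most $4$.

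\begin{thm}[Superconcentration]\label{thm:var}
For every Lipschitz parameter $f$ and every $s\ge0$,
\[
\var f\le \frac{Cn}{\log n}\qquad\text{and}\qquad
\PP\left(|f-\E f|\ge s\sqrt{\frac n{\log n}}\right)\le Ce^{-cs}.
\]
The same bounds hold under $\PP(\cdot\,|\,\cS)$.
\end{thm}

\begin{thm}[Optimality]\label{thm:opt}
For every $\eps>0$ there is $c_\eps>0$ such that, for all large $n$, some Lipschitz parameter $f$ satisfies
\[
\var f\ge \frac{c_\eps\, n}{(\log n)^{1+\eps}},
\]
both under $\PP$ and under $\PP(\cdot\,|\,\cS)$.
\end{thm}

We next describe the noise, and the objects whose sensitivity we measure.

\begin{defi}[Resampling procedure]
Start from $\omega^0=\omega$ with law $\PP$, and apply each transposition of $H$ at rate $1/(4m)$, independently. We denote by $\omega^t$ the matching at time $t$.
\end{defi}

Each edge is rewired at rate $1-1/m$. The expected fraction of edges modified by time $t$ is therefore at most $t$.

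A {\em labelling rule} is a family $(\mu_\omega)_{\omega\in\Omega}$ of probability measures on $[-1,1]^n$ such that, for $\gamma\in\Gamma$, the measure $\mu_{\gamma\omega}$ is the image of $\mu_\omega$ under the induced permutation of coordinates. No continuity in $\omega$ is required. The uniform measure on maximum independent sets, on maximum cuts or on minimum bisections is a labelling rule, and so is the Ising or hard-core Gibbs measure. Given $(\omega,\omega^t)$, draw $\sigma$ from $\mu_\omega$ and $\sigma'$ from $\mu_{\omega^t}$ independently. With $\bar\sigma=n^{-1}\sum_v\sigma_v$, the centered overlap is
\[
Q_t=\frac1n\sum_{v=1}^n(\sigma_v-\bar\sigma)(\sigma'_v-\bar\sigma').
\]

\begin{thm}[Noise sensitivity]\label{thm:chaos}
For every labelling rule and every $t\ge0$,
\[
\E Q_t^2\le Cn^{-c\min(t,1)}.
\]
The same bound holds conditionally on $\omega$ and $\omega^t$ both being simple.
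\end{thm}

For instance, let $t\log n\to\infty$. Uniformly chosen maximum independent sets $I$ of $\omega$ and $I'$ of $\omega^t$ satisfy $|I\cap I'|=|I||I'|/n+o(n)$ in probability, as unrelated sets would. Uniformly chosen minimum bisections are asymptotically orthogonal.

The scale $\log n$ has a simple explanation. Functions orthogonal to all polynomials of degree $L$ in the edge indicators relax at rate at least $L/2$. We therefore take as correction term $\cX$ the projection of $f$ on these polynomials. An invariant polynomial of degree $L$ counts subgraphs with at most $L$ edges. In a regular graph, such counts can only vary through cycles, and a typical switching is at distance of order $\log n$ from all short cycles. This leads to our main inequalities: for a Lipschitz parameter $f$ and $1\le L\le m/2$,
\begin{equation}\label{eq:main}
\var(f-\cX)\le\frac{dn}{4L}\qquad\text{and}\qquad \var\,\cX\le 4dL(d-1)^L.
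\end{equation}

\begin{remark*}[Origin of the ideas]
The use of the variance formula after subtraction of a correction term is taken from \cite{BL22}. We run the implication in the opposite direction, from fast decorrelation to small variance, and our correction term is not explicit. That a symmetry can push the Fourier spectrum to high degrees is the theme of Bourgain and Kalai \cite{BK97}, and of \cite{Cha23} for gauge symmetry. The spectrum of the switching chain was computed by Diaconis and Holmes \cite{DH02}. That short cycles govern fluctuations on regular graphs is familiar from \cite{Jan95}.
\end{remark*}

\begin{remark*}[Power savings]
For specific models the variance is predicted to be at most $n^{1-c}$ \cite{PR10}. We do not prove this. In rotationally invariant first-passage percolation, the bound $n/\log n$ has recently been improved by a power \cite{BSS26,AB26}. Theorem \ref{thm:opt} shows that, in our setting, such an improvement must use more than the Lipschitz property.
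\end{remark*}

\subsection{Extension to spin glasses}

Attach independent uniform signs $J_e\in\{\pm1\}$ to the edges of $\omega$. For $0<\beta<\infty$, let
\[
F_\beta=\frac1\beta\log\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\beta\sum_{e=uv}J_e\sigma_u\sigma_v\Big),
\]
and let $F_\infty=\max_\sigma\sum_{e=uv}J_e\sigma_u\sigma_v$. This is the Bethe lattice spin glass, for which \cite{PR10} predicts a variance $o(n)$.

\begin{thm}[Superconcentration]\label{thm:sg}
For every $\beta\in(0,\infty]$, the variance of $F_\beta$ over the graph and the signs is at most $Cn/\log n$. The same bound holds conditionally on $\cS$.
\end{thm}

\paragraph{Organization of the paper.}
Section \ref{sec:prelim} sets up the variance formula and an estimate on short cycles. Section \ref{sec:high} proves Theorems \ref{thm:var} and \ref{thm:chaos}, granted two lemmas on polynomials which are established in Section \ref{sec:poly}. Theorem \ref{thm:opt} is proved in Section \ref{sec:opt} and Theorem \ref{thm:sg} in Section \ref{sec:sg}.

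\section{Preliminaries}\label{sec:prelim}

In this section, $L$ is an integer with $1\le L\le m/2$.

\subsection{Variance and noise sensitivity}

The process $(\omega^t)$ is reversible for $\PP$. Its generator is $\Delta=\frac1{4m}\sum_\tau\nabla_\tau$, where the sum runs over the $m(2m-1)$ transpositions. We write $P_t=e^{t\Delta}$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\PP)$. The Dirichlet form is
\[
\cE(g,h)=-\langle g,\Delta h\rangle=\frac1{8m}\sum_\tau\E[\nabla_\tau g\,\nabla_\tau h],\qquad \cE(g)=\cE(g,g).
\]
Note that $\cE(g)\le\frac m4\max_\tau\E(\nabla_\tau g)^2$.

A {\em partial matching} is a set $A$ of disjoint pairs of half-edges. Let $\one_A(\omega)=\one\{A\subset\omega\}$, and let $V_L$ be the span of the functions $\one_A$ with $|A|\le L$. It contains the constants. Let $\Pi$ be the orthogonal projection on $V_L$. The space $V_L$ is stable under permutations of $H$, so $\Pi$ commutes with all of them, and hence with $\Delta$.

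\begin{lem}[Spectrum of the switching chain]\label{lem:spec}
The eigenvalues of $-\Delta$ are at most $L$ on $V_L$, at least $L/2$ on $V_L^\perp$, and at least $1/4$ on the orthogonal complement of the constants.
\end{lem}

A short proof is given in Section \ref{sec:poly}. We combine this lemma with the formula
\[
\var\, g=\int_0^\infty\cE(g,P_tg)\,dt,
\]
which is the continuous-time counterpart of the resampling formula behind \cite{BLZ20,BL22}.

\begin{lem}[Variance and noise sensitivity]\label{lem:var}
For every $g:\Omega\to\mathbb R$ and $t\ge0$,
\[
\var\, g\le4\cE(g),\qquad \|g-\Pi g\|^2\le\frac{2\cE(g)}L,\qquad
\langle g,P_tg\rangle\le\|\Pi g\|^2+e^{-tL/2}\|g\|^2.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:spec}, $\cE(g,P_tg)\le e^{-t/4}\cE(g)$. The function $h=g-\Pi g$ is centered and satisfies $\cE(h,P_th)\le e^{-tL/2}\cE(h)\le e^{-tL/2}\cE(g)$. Integration in $t$ gives the first two bounds. The third follows from $\langle g,P_tg\rangle=\langle\Pi g,P_t\Pi g\rangle+\langle h,P_th\rangle$.
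\end{proof}

\subsection{Short cycles}

A walk is {\em non-backtracking} if it never leaves a vertex through the half-edge by which it has just arrived. A half-edge $x$ is {\em bad} in $\omega$ if some non-backtracking walk of at most $L$ steps starts through $x$ and visits a vertex twice. The starting vertex counts as visited.

A {\em leaf} of a partial matching $A$ is a vertex carrying exactly one half-edge used by $A$. For $R\subset[n]$, set
\[
\cK_R(\omega)=\{A\subset\omega:\ |A|\le L\text{ and all leaves of $A$ belong to $R$}\}.
\]

\begin{lem}\label{lem:bad}
\begin{enumerate}
\item[(i)] Each half-edge is bad with probability at most $q:=2L(d-1)^L/n$.
\item[(ii)] If $A\in\cK_R(\omega)$ uses a half-edge $x$ at a vertex $v$, then $x$ is bad or $v$ is within distance $L$ of $R\setminus\{v\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A non-backtracking walk of $\ell$ steps starting through $x$ is specified by one of $(d-1)^{\ell-1}$ sequences of exit choices. Fix such a sequence, reveal the first $\ell-1$ steps, and suppose that they visit distinct vertices. The last step ends at a half-edge which is uniform among $2m-2\ell+1\ge m$ possibilities, of which at most $d\ell$ are at visited vertices. The first repetition thus occurs at step $\ell$ with probability at most $2\ell/n$. Sum over the sequences and over $\ell\le L$.

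(ii) Walk inside $A$, starting through $x$. Each new vertex outside $R$ is not a leaf, so the walk can leave it by an edge of $A$ that has not been used. Within $|A|$ steps, the walk repeats a vertex or reaches $R\setminus\{v\}$.
\end{proof}

\section{High-level proof of the main results}\label{sec:high}

Let $\Gamma_R$ be the subgroup of $\Gamma$ which maps each vertex of $R$ to itself. Both proofs rest on the next lemma, which is where regularity is used.

\begin{lem}[Invariant polynomials]\label{lem:key}
If $p\in V_L$ is invariant under $\Gamma_R$, then $\cK_R(\omega)=\cK_R(\omega')$ implies $p(\omega)=p(\omega')$.
\end{lem}

\subsection{High-level proof of Theorem \ref{thm:var}}

For $\tau=(x\,y)$, let $B_\tau$ be the event that $x$ or $y$ is bad in $\omega$ or in $\tau\omega$. Since $\tau\omega$ is uniform, $\PP(B_\tau)\le4q$. Define
\[
\Eb(g)=\frac1{8m}\sum_\tau\E\big[(\nabla_\tau g)^2\one_{B_\tau}\big].
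\]

\begin{lem}[The correction term]\label{lem:corr}
Let $g$ be invariant and $\cX=\Pi g$. Then $\var\,\cX\le4\Eb(g)$, and
\begin{equation}\label{eq:poincare}
\var\, g\le\frac{2\cE(g)}{L}+4\Eb(g).
\end{equation}
\end{lem}

\begin{proof}
The function $\cX$ is invariant because $\Pi$ commutes with $\Gamma$. Outside $B_\tau$, Lemma \ref{lem:bad}(ii) shows that no member of $\cK_\emptyset(\omega)$ or of $\cK_\emptyset(\tau\omega)$ uses $x$ or $y$. The matchings $\omega$ and $\tau\omega$ differ only in the pairs containing $x$ or $y$, so these two families coincide. By Lemma \ref{lem:key}, $\nabla_\tau\cX=0$ outside $B_\tau$. As $\Pi$ commutes with $\Delta$, the Cauchy--Schwarz inequality gives
\[
\cE(\cX)=\cE(g,\cX)=\frac1{8m}\sum_\tau\E[\nabla_\tau g\,\nabla_\tau\cX\,\one_{B_\tau}]\le\sqrt{\Eb(g)\,\cE(\cX)}.
\]
Hence $\cE(\cX)\le\Eb(g)$. Both claims now follow from Lemma \ref{lem:var} and the identity $\var\, g=\var\,\cX+\|g-\cX\|^2$.
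\end{proof}

A Lipschitz parameter satisfies $\cE(f)\le m/4$ and $\Eb(f)\le mq$, which proves \eqref{eq:main}. For the rest of the paper we choose
\begin{equation}\label{eq:L}
L=\left\lfloor\frac{\log n}{2\log(d-1)}\right\rfloor,\qquad\text{so that}\qquad q\le n^{-1/3}.
\end{equation}
The bound $\var f\le Cn/\log n$ follows.

For the tails, we apply the variance bound to exponentials, as Bena\"im and Rossignol did in first-passage percolation \cite{BR08}. Assume $\E f=0$ and set $M(\lambda)=\E e^{\lambda f}\ge1$. Revealing the pairs of $\omega$ one by one gives a Doob martingale for $f$ with $m$ increments. They are bounded by $1$, since two choices of a partner are related by a switching \cite{Wor99}. Thus $M(\lambda)\le e^{\lambda^2m/2}$.

Suppose that $\lambda^2m\le(\log n)/12$. The invariant function $g=e^{\lambda f/2}$ satisfies $|\nabla_\tau g|\le|\lambda|g$. Therefore
\[
\cE(g)\le\frac m4\lambda^2M(\lambda),\qquad
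\Eb(g)\le\frac m4\lambda^2\sqrt{4qM(2\lambda)}\le\frac m2\lambda^2n^{-1/12}M(\lambda).
\]
By \eqref{eq:poincare}, we get $M(\lambda)-M(\lambda/2)^2\le a\lambda^2M(\lambda)$ with $a=Cn/\log n$. Take $\lambda=\pm c\sqrt{(\log n)/n}$, with $c$ so small that $\lambda^2m\le(\log n)/12$ and $a\lambda^2\le1/2$. We iterate the inequality and use $M(2^{-i}\lambda)^{2^i}\to1$ to find
\[
M(\lambda)\le\prod_{i\ge0}\big(1-4^{-i}a\lambda^2\big)^{-2^i}\le e^{4a\lambda^2}\le e^2.
\]
Markov's inequality gives the tail bound under $\PP$.

Conditioning on $\cS$ multiplies the expectation of a nonnegative variable by at most $C$. In particular it moves the mean of $f$ by at most $C\sqrt{n/\log n}$. Both bounds therefore persist under $\PP(\cdot\,|\,\cS)$. \qed

\subsection{High-level proof of Theorem \ref{thm:chaos}}

Let
\[
c_{uv}(\omega)=\int(\sigma_u-\bar\sigma)(\sigma_v-\bar\sigma)\,d\mu_\omega(\sigma),\qquad p_{uv}=\Pi c_{uv}.
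\]
We have $|c_{uv}|\le4$ and $\sum_vc_{uv}=0$. For $\gamma\in\Gamma$ we have $c_{\gamma u,\gamma v}(\gamma\omega)=c_{uv}(\omega)$, and the same identity holds for $p_{uv}$. By Lemma \ref{lem:var},
\begin{equation}\label{eq:overlap}
\E Q_t^2=\frac1{n^2}\sum_{u,v}\langle c_{uv},P_tc_{uv}\rangle\le16e^{-tL/2}+\frac1{n^2}\sum_{u,v}\|p_{uv}\|^2.
\end{equation}

Fix $u$. Call a vertex $v$ {\em good} if its distance to $u$ exceeds $L$ and no half-edge at $v$ is bad. We claim that $p_{uv}(\omega)$ takes the same value at all good vertices $v$.

If $v$ is good, Lemma \ref{lem:bad}(ii) shows that no member of $\cK_{\{u,v\}}(\omega)$ touches $v$. Hence $\cK_{\{u,v\}}(\omega)=\cK_{\{u\}}(\omega)$. Let $v'$ be another good vertex, and let $\pi\in\Gamma$ exchange $(v,i)$ and $(v',i)$ for each $i$ and fix the other half-edges. The members of $\cK_{\{u\}}(\omega)$ avoid $v$ and $v'$, so
\[
\cK_{\{u,v\}}(\pi\omega)=\pi\cK_{\{u,v'\}}(\omega)=\pi\cK_{\{u\}}(\omega)=\cK_{\{u\}}(\omega)=\cK_{\{u,v\}}(\omega).
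\]
The function $p_{uv}$ is invariant under $\Gamma_{\{u,v\}}$. Lemma \ref{lem:key} gives $p_{uv'}(\omega)=p_{uv}(\pi\omega)=p_{uv}(\omega)$, as claimed.

If at least half of the vertices are good, let $p^*(\omega)$ be this common value and let $\cB(\omega)$ be the set of the other vertices. Otherwise let $p^*=0$ and $\cB=[n]$. In both cases
\[
p_{uv}=p^*\ \text{ for }v\notin\cB,\qquad\text{and}\qquad n(p^*)^2\le2\sum_vp_{uv}^2.
\]
A ball of radius $L$ has at most $3(d-1)^L$ vertices. Lemma \ref{lem:bad}(i) thus gives $\E|\cB|\le2\big(dqn+3(d-1)^L\big)\le Cqn$. Set $S=\sum_v\|p_{uv}\|^2$. Since $\Pi$ is an orthogonal projection and $\sum_vc_{uv}=0$,
\[
S=\E\sum_vc_{uv}\,p_{uv}=\E\sum_{v\in\cB}c_{uv}(p_{uv}-p^*)\le4\sqrt{\E|\cB|}\,(1+\sqrt2)\sqrt S.
\]
Hence $S\le Cqn$. Inserting this in \eqref{eq:overlap} and using \eqref{eq:L}, we obtain $\E Q_t^2\le 16n^{-ct}+Cn^{-1/3}$.

Finally, the operator $P_t$ is positive semidefinite and fixes the constants. So $\omega$ and $\omega^t$ are both simple with probability $\langle\one_\cS,P_t\one_\cS\rangle\ge\PP(\cS)^2\ge c$. This gives the conditional statement. \qed

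\section{Polynomials in the edge indicators}\label{sec:poly}

\subsection{Proof of Lemma \ref{lem:spec}}

The irreducible representations of the symmetric group of $H$ are indexed by the Young diagrams $\mu=(\mu_1\ge\mu_2\ge\cdots)$ with $2m$ boxes. We use two standard facts \cite{Dia88,Sag01}.
\begin{enumerate}
\item[(a)] The sum of all transpositions acts on the representation $\mu$ as the scalar $\kappa(\mu)=\sum_{(i,j)\in\mu}(j-i)$.
\item[(b)] By the branching rule, this representation contains a nonzero vector fixed by the pointwise stabilizer of a set of $r$ half-edges if and only if $\mu_1\ge2m-r$.
\end{enumerate}

By (a), $-\Delta$ acts on a subrepresentation of $L^2(\PP)$ of type $\mu$ as the scalar $e(\mu)=\frac1{4m}\big(\binom{2m}2-\kappa(\mu)\big)$. Let $s=2m-\mu_1$. From $\kappa(\mu)\le\sum_i\binom{\mu_i}2$ we get
\[
\binom{2m}2-\kappa(\mu)\ge\frac12\sum_i\mu_i(2m-\mu_i)\ge ms.
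\]
List the $s$ boxes below the first row in reading order. The $r$-th one lies in a row of index at most $r+1$, so it contributes at least $-r$ to $\kappa(\mu)$. Hence
\[
\binom{2m}2-\kappa(\mu)\le\binom{2m}2-\binom{2m-s}2+\frac{s(s+1)}2=2ms.
\]
We conclude that $s/4\le e(\mu)\le s/2$. The action on $\Omega$ is transitive, so $s=0$ corresponds to the constants only. It remains to show that $V_L$ is the sum of the isotypic components with $s\le2L$.

If $|A|\le L$, then $\one_A$ is fixed by the pointwise stabilizer of a set of $2L$ half-edges, and so are its isotypic projections. By (b), these projections vanish when $s>2L$.

Conversely, let $U\subset L^2(\PP)$ be irreducible with $s\le2L$. By (b), it contains some $h\ne0$ fixed by the pointwise stabilizer of a set $Y$ of $2L$ half-edges. Two perfect matchings with the same pairs inside $Y$ lie in the same orbit of this stabilizer. So $h$ is a function of the indicators of the pairs inside $Y$, and hence a polynomial in them. Each nonzero monomial is some $\one_A$ with $|A|\le L$. Thus $U\cap V_L\ne\{0\}$, and $U\subset V_L$ by irreducibility. \qed

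\subsection{Proof of Lemma \ref{lem:key}}

Let $a_A$ be the average of $\one_{\gamma A}$ over $\gamma\in\Gamma_R$. Since $p$ is invariant under $\Gamma_R$, it is a linear combination of the $a_A$ with $|A|\le L$. Let $V(A)$ be the set of vertices touched by $A$. We show by induction on $|V(A)\setminus R|$ that $a_A(\omega)$ is a function of $\cK_R(\omega)$ whenever $|A|\le L$.

If all leaves of $A$ are in $R$, the same is true of each $\gamma A$. Then $\gamma A\subset\omega$ if and only if $\gamma A\in\cK_R(\omega)$, and the claim holds. This covers the case $V(A)\subset R$.

Suppose now that $A$ has a leaf $w\notin R$. Let $\{x,y\}$ be the pair of $A$ with $y$ at $w$, and let $A^-=A\setminus\{\{x,y\}\}$. In a perfect matching, $x$ has exactly one partner. Therefore
\begin{equation}\label{eq:leaf}
\one_{A^-}=\sum_{z}\one_{A^-\cup\{\{x,z\}\}},
\end{equation}
where $z$ runs over the half-edges other than $x$ which are not used by $A^-$. Let $T=(R\cup V(A))\setminus\{w\}$. There are two kinds of terms.
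\begin{itemize}
\item If $z$ is at a vertex outside $T$, then $A^-\cup\{\{x,z\}\}=\gamma A$ for some $\gamma\in\Gamma_R$, because all vertices carry the same number of half-edges. There is at least one such term, namely $z=y$.
\item If $z$ is at a vertex of $T$, then $A^-\cup\{\{x,z\}\}$ has $|A|$ pairs and touches fewer vertices outside $R$ than $A$ does.
\end{itemize}
The partial matching $A^-$ also touches fewer vertices outside $R$. Averaging \eqref{eq:leaf} over $\Gamma_R$ expresses a positive multiple of $a_A$ as a linear combination of functions covered by the induction hypothesis. \qed

\section{Optimality of the variance bound}\label{sec:opt}

We prove Theorem \ref{thm:opt}. We may assume $\eps<1/2$, and constants may now depend on $\eps$. Let $k$ be the largest integer such that
\[
\delta:=(d-1)^k/n\le(\log n)^{-\eps}.
\]
Then $k$ is of order $\log n$ and $\delta$ is of order $(\log n)^{-\eps}$. Fix an integer $b\ge3+1/\eps$ and set $K=2^b$, so that $k\delta^{b+1}\le C\delta^4$.

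Let $X$ be the number of cycles of length $k$. Let $F$ be the largest size of a set of such cycles which uses each edge at most $K$ times. Deleting an edge lowers $F$ by an amount between $0$ and $K$, so $f=F/(2K)$ is a Lipschitz parameter. We will show that $\var X\ge c\delta n/\log n$, and that $Y=X-F$ has much smaller variance.

\paragraph{Step 1: exploration.}
Let $\tau=(x\,y)$, with $x$ and $y$ at distinct vertices. The other switchings belong to $\Gamma$ and do not affect invariant functions. Declare the vertices of $x$ and $y$ discovered, and reveal the partners of $x$ and $y$. Then reveal, in breadth-first order, all pairs with a half-edge within distance $k/2$ of the vertices found so far. This takes at most $C\sqrt{\delta n}$ steps.

Call a step a {\em collision} if the partner is found at a vertex which was already discovered. Each step is a collision with conditional probability at most $C\sqrt{\delta/n}$. The number $\rho$ of collisions thus satisfies $\PP(\rho\ge i)\le(C\delta)^i/i!$. For fixed integers $r,j\ge0$, it follows that
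\begin{equation}\label{eq:rho}
\E\big[2^{r\rho}\one\{\rho\ge j\}\big]\le C_{r,j}\,\delta^j.
\end{equation}

Let $N_x$ be the number of $k$-cycles of $\omega$ which use $x$. Let $D$ and $D'$ be the numbers of $k$-cycles which use $x$ or $y$, in $\omega$ and in $\tau\omega$ respectively. They have the same law, and $\nabla_\tau X=D'-D$. The revealed graph is a forest with $\rho$ extra edges, and it contains the cycles counted by $D$. Hence $N_x\le D\le2^\rho$, and $N_x\ge2$ implies $\rho\ge2$.

\paragraph{Step 2: the cycle count.}
A direct count gives
\[
\E X=\frac{n(n-1)\cdots(n-k+1)\,(d(d-1))^k}{2k\,(2m-1)(2m-3)\cdots(2m-2k+1)}=(1+o(1))\frac{(d-1)^k}{2k}.
\]
By symmetry, $\E N_x=k\,\E X/m=(1+o(1))\delta/d$. Together with \eqref{eq:rho}, this yields
\[
\PP(D>0)\ge\E N_x-\E[N_x\one\{N_x\ge2\}]\ge c\delta.
\]

Suppose that $\rho\le1$ and that neither of the first two steps is a collision. The revealed graph then consists of the pairs of $x$ and $y$, four disjoint trees rooted at their endpoints, and at most one extra edge. The cycles counted by $D'$ use only the two new pairs and revealed edges. For $D>0$, the extra edge must join the trees at the two ends of an old pair. For $D'>0$, it must join the trees at the two ends of a new pair. These conditions are incompatible. Therefore $\PP(D>0,D'>0)\le C\delta^2+C/n$, and $\PP(\nabla_\tau X\ne0)\ge c\delta$.

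It follows that $\cE(X)\ge c\delta n$. Since $X\in V_k$, Lemma \ref{lem:spec} with $k$ in place of $L$ gives
\[
\var X\ge\frac{\cE(X)}k\ge\frac{c\delta n}{\log n}.
\]

\paragraph{Step 3: overloaded edges.}
Call a $k$-cycle {\em blocked} if one of its edges lies in more than $K$ cycles of length $k$. Deleting the pairs of $x$ and $y$ from $\omega$ lowers $X$ by $D$, and lowers $F$ by an amount between $0$ and $D$. The latter amount equals $D$ if none of these $D$ cycles is blocked, since they can then be added to any admissible set of cycles. The same deletion in $\tau\omega$ leaves the same graph. Hence $|\nabla_\tau Y|\le D+D'$. Moreover $\nabla_\tau Y=0$ unless a blocked cycle uses $x$ or $y$, in $\omega$ or in $\tau\omega$.

The expected total number of blocked cycles is at most $m\,\E[N_x\one\{N_x>K\}]$. By symmetry and \eqref{eq:rho}, the expected number of those which use $x$ is at most
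\[
k\,\E[N_x\one\{N_x>K\}]\le k\,\E[2^\rho\one\{\rho>b\}]\le Ck\delta^{b+1}\le C\delta^4.
\]
Also $\E(\nabla_\tau Y)^4\le C$, by \eqref{eq:rho}. The Cauchy--Schwarz inequality gives $\cE(Y)\le C\delta^2n$ and $\Eb(Y)\le Cn\sqrt q$. From \eqref{eq:poincare} and \eqref{eq:L},
\[
\var\,Y\le\frac{C\delta^2n}{\log n}+Cn^{5/6}=o(\var X).
\]
Thus $\var f\ge cn/(\log n)^{1+\eps}$ under $\PP$.

\paragraph{Step 4: simple graphs.}
If exactly one of $\omega$ and $\tau\omega$ is simple, then $x$ or $y$ lies on a loop or a double edge of the other. This has probability at most $C/n$, so $\cE(\one_\cS)\le C$. Lemma \ref{lem:var} gives $\|\one_\cS-\Pi\one_\cS\|^2\le C/\log n$. With Lemma \ref{lem:corr}, we find that every invariant $g$ satisfies
\[
|\cov(g,\one_\cS)|\le|\cov(\Pi g,\one_\cS)|+|\cov(g,\one_\cS-\Pi\one_\cS)|\le2\sqrt{\Eb(g)}+C\sqrt{\frac{\var\, g}{\log n}}.
\]
Center $f$ so that $\E f=0$. Taking $g=f$ gives $|\E[f\,|\,\cS]|\le C\sqrt n/\log n$. For $g=f^2$, Theorem \ref{thm:var} gives $\E f^4\le Cn^2/(\log n)^2$. Since $|\nabla_\tau g|\le2|f|+1$, we also have $\Eb(g)\le Cn^2\sqrt q\le Cn^{11/6}$. Consequently
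\[
\var(f\,|\,\cS)=\var f+O\big(n/(\log n)^{3/2}\big).
\]
As $\eps<1/2$, the lower bound holds under $\PP(\cdot\,|\,\cS)$ as well. \qed

\section{Spin glasses}\label{sec:sg}

We prove Theorem \ref{thm:sg}. Adding or deleting an edge changes $F_\beta$ by at most $1$. Hence $\frac14\E[F_\beta\,|\,\omega]$ is a Lipschitz parameter, and Theorem \ref{thm:var} gives
\[
\var\big(\E[F_\beta\,|\,\omega]\big)\le Cn/\log n.
\]

For the variance over the signs we use gauge symmetry, following the idea of \cite{Cha23}. Fix $\omega$ and expand
\[
F_\beta=\sum_{A\subset\omega}\widehat F(A)\prod_{e\in A}J_e.
\]
Flipping the signs of all non-loop edges at a vertex leaves $F_\beta$ unchanged. So $\widehat F(A)=0$ whenever $A$ has a leaf. By Lemma \ref{lem:bad}(ii), a nonempty set $A$ with $|A|\le L$ and $\widehat F(A)\neq0$ must contain an edge with a bad half-edge. Flipping one sign changes $F_\beta$ by at most $2$, so $\sum_{A\ni e}\widehat F(A)^2\le1$ for every edge $e$. Therefore
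\[
\var(F_\beta\,|\,\omega)\le\sum_{1\le|A|\le L}\widehat F(A)^2+\frac1L\sum_A|A|\,\widehat F(A)^2\le\#\{\text{bad half-edges}\}+\frac mL.
\]
The right-hand side has expectation at most $2mq+m/L\le Cn/\log n$. The law of total variance proves the theorem under $\PP$, and conditioning on $\cS$ costs a factor of at most $1/\PP(\cS)$. \qed

\begin{thebibliography}{99}

\bibitem{AB26} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124, 2026.

\bibitem{BSS26} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214, 2026.

\bibitem{BR08} M. Bena\"im and R. Rossignol. Exponential concentration for first passage percolation through modified Poincar\'e inequalities. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 44, 2008.

\bibitem{BKS03} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. {\em Ann. Probab.} 31, 2003.

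\bibitem{BL22} C. Bordenave and J. Lee. Noise sensitivity for the top eigenvector of a sparse random matrix. {\em Electron. J. Probab.} 27, 2022.

\bibitem{BLZ20} C. Bordenave, G. Lugosi and N. Zhivotovskiy. Noise sensitivity of the top eigenvector of a Wigner matrix. {\em Probab. Theory Related Fields} 177, 2020.

\bibitem{BK97} J. Bourgain and G. Kalai. Influences of variables and threshold intervals under group symmetries. {\em Geom. Funct. Anal.} 7, 1997.

\bibitem{Cha14} S. Chatterjee. {\em Superconcentration and Related Topics}. Springer, 2014.

\bibitem{Cha23} S. Chatterjee. Spin glass phase at zero temperature in the Edwards--Anderson model. arXiv:2301.04112, 2023.

\bibitem{CKS24} W.-K. Chen, H. Kim and A. Sen. Disorder chaos in short-range, diluted, and L\'evy spin glasses. Preprint, 2024.

\bibitem{CP18} W.-K. Chen and D. Panchenko. Disorder chaos in some diluted spin glass models. {\em Ann. Appl. Probab.} 28, 2018.

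\bibitem{Dia88} P. Diaconis. {\em Group Representations in Probability and Statistics}. Institute of Mathematical Statistics, 1988.

\bibitem{DH02} P. Diaconis and S. Holmes. Random walks on trees and matchings. {\em Electron. J. Probab.} 7, 2002.

\bibitem{DSS16} J. Ding, A. Sly and N. Sun. Maximum independent sets on random regular graphs. {\em Acta Math.} 217, 2016.

\bibitem{Jan95} S. Janson. Random regular graphs: asymptotic distributions and contiguity. {\em Combin. Probab. Comput.} 4, 1995.

\bibitem{PR10} G. Parisi and T. Rizzo. Large deviations of the free energy in diluted mean-field spin-glass. {\em J. Phys. A} 43, 2010.

\bibitem{Sag01} B. Sagan. {\em The Symmetric Group}. Second edition, Springer, 2001.

\bibitem{Wor99} N. Wormald. Models of random regular graphs. In {\em Surveys in Combinatorics, 1999}, Cambridge University Press, 1999.

\end{thebibliography}

\end{document}
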